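\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage[colorlinks, linkcolor = blue, citecolor = blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Met}{\mathrm{Met}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\PSC}{\mathrm{PSC}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\title{Moduli spaces of Riemannian metrics as Hilbert manifolds}
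\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Wheeler's superspace, the space of isometry classes of Riemannian metrics on a closed manifold of dimension at least two, is locally homeomorphic to Hilbert space exactly at those points which are not flat tori. On a closed orientable three-manifold, we show that the moduli space of metrics with positive scalar curvature (PSC) is either empty or homeomorphic to the whole superspace. For spherical space forms, both spaces are homeomorphic to Hilbert space. The method also answers a 1976 question of West on hyperspaces of compact connected Lie groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected, smooth manifold of dimension $n\geq 2$. We write $\Met(M)$ for the space of Riemannian metrics with the $C^\infty$ topology, and $\Met_{\PSC}(M)$ for the open subset of metrics with positive scalar curvature. The corresponding \textbf{moduli spaces} are the quotients
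\[
\cM(M)=\Met(M)/\Diff(M),\qquad \cM_{\PSC}(M)=\Met_{\PSC}(M)/\Diff(M)\,.
\]
Following J. Wheeler \cite{Wh}, $\cM(M)$ is also called \textbf{superspace}. An \textbf{$\ell^2$-manifold} is a separable metrizable space that is locally homeomorphic to the Hilbert space $\ell^2$.

Our aim is to determine the topological type of these quotients. This involves a local problem, the structure of $\cM(M)$ near a metric with symmetries, and a global one, the homotopy type of $\cM_{\PSC}(M)$ in dimension three.

The study of the local problem began with D. Ebin \cite{Eb}, whose slice theorem shows that $\cM(M)$ is a manifold near every metric with trivial isometry group. A. Fischer \cite{Fi} and J.-P. Bourguignon \cite{Bo} stratified $\cM(M)$ by symmetry type. Symmetric metrics have since been treated as singular points, to be resolved by adding extra data \cite{Fi2,Gi}, and it is commonly stated that $\cM(M)$ has in general no manifold structure of any kind (see, for example, \cite[Section 2.1]{DKT}). As far as we know, the homeomorphism type near these points had not been determined. The closest work is that of I. Belegradek \cite{Be}, who identified the local type of the space of nonnegatively curved two-spheres, in the Gromov--Hausdorff topology, at metrics without symmetries.

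We first show that, topologically, almost none of these points is singular.

\begin{theorem}\label{thm:local}
A point $[g]\in\cM(M)$ has a neighborhood homeomorphic to an open subset of $\ell^2$ if and only if $(M,g)$ is not a flat torus. Hence $\cM(M)$ is an $\ell^2$-manifold if and only if $M$ is not diffeomorphic to $T^n$.
\end{theorem}

Since $\ell^2$-manifolds are classified by their homotopy types, we obtain the following consequence.

\begin{corollary}
The moduli spaces of metrics on $M$ with positive scalar, Ricci or sectional curvature, or with negative sectional curvature, are $\ell^2$-manifolds. Two such moduli spaces are homeomorphic if and only if they are homotopy equivalent.
\end{corollary}

\begin{remark}
When $g$ is not homogeneous, Theorem \ref{thm:local} follows quickly by combining theorems of Ebin, Antonyan and Toru\'nczyk. The difficulty lies at homogeneous metrics, such as the round spheres.
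\end{remark}

Concerning the global problem, F. Cod\'a Marques \cite{Ma} proved that $\cM_{\PSC}(M)$ is path-connected, if nonempty, for every orientable three-manifold. R. Bamler and B. Kleiner \cite{BK} later proved that $\Met_{\PSC}(M)$ is then contractible. This does not determine the moduli space, even for $M=S^3$, because contractibility does not pass to orbit spaces (consider $S^\infty/S^1$). Contractibility results for the smaller moduli space of locally conformally flat PSC metrics were obtained by J. Deng \cite{De}.

T.-K. A. Chow and Y. Li \cite{CL} observed that the Bamler--Kleiner deformation is built from canonical objects, and so respects every compact group of symmetries. They proved the following. Here $X^G$ is the fixed set of $G$ in $X$, and $\Met_1(M)$ is the space of metrics of constant curvature $1$.

\begin{theorem}[{Chow--Li \cite[Theorem 1.1 and Section 5.2]{CL}}]\label{thm:CL}
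Let $M$ be an orientable three-manifold admitting a PSC metric, and let $G\subset\Diff(M)$ be a compact Lie group.
\begin{enumerate}[label=(\alph*)]
\item $\Met_{\PSC}(M)^G$ is nonempty and contractible.
\item If $M$ is a spherical space form, then $\Met_1(M)^G$ is empty or weakly contractible.
\end{enumerate}
\end{theorem}

By using this for many groups $G$ at once, we can pass to the quotient.

\begin{theorem}\label{thm:psc}
Let $M$ be an orientable three-manifold admitting a PSC metric.
\begin{enumerate}[label=(\alph*)]
\item The inclusion $\cM_{\PSC}(M)\hookrightarrow\cM(M)$ is homotopic to a homeomorphism.
\item If $M$ is a spherical space form, then $\cM_{\PSC}(M)$ and $\cM(M)$ are both homeomorphic to $\ell^2$.
\end{enumerate}
In particular, the moduli space of PSC metrics on $S^3$ is contractible.
\end{theorem}

The result that we take from \cite{CL} establishes contractibility separately for each symmetry group. We show that statements of this kind descend to orbit spaces, and that it is enough to know them for groups whose identity component is a torus. The second point rests on R. Oliver's transfer \cite{Ol2,LMM}, used in the way familiar from the Conner conjecture \cite{Ol}.

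For Theorem \ref{thm:local}, we apply this to the infinitesimal deformations of $g$ which break its symmetry. If a group $K$ of isometries is not transitive, the $K$-invariant deformations form an infinite-dimensional vector space, which stays contractible when the origin is removed. Transitive groups do not have this property, but they can be ignored unless a torus acts transitively. This is the source of the single exception.

Finally, let $G$ be a compact connected Lie group, and let $2^G$ be the space of its nonempty closed subsets with the Hausdorff metric, on which $G$ acts by left translations. J. West \cite{We} asked whether $2^G/G$ is a Hilbert cube (see also \cite{Pe}). H. Toru\'nczyk and West \cite{TW} showed that it is not for $G=S^1$. S. Antonyan showed that it is always an absolute retract \cite{An03}, and that it is a Hilbert cube manifold away from one point \cite{An06}. Our method gives the complete list.

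\begin{theorem}\label{thm:west}
For a compact connected Lie group $G$, the space $2^G/G$ is homeomorphic to the Hilbert cube if and only if $G$ is not abelian.
\end{theorem}

The paper is arranged as follows.

In Section 2, we prove the criterion for passing from fixed sets to orbit spaces. In Sections 3 and 4, we study orbit spaces of linear actions, which are the local models for $\cM(M)$.

In Section 5, we prove Theorems \ref{thm:local} and \ref{thm:psc}. Theorem \ref{thm:CL} is used only for the latter. In Section 6, we prove Theorem \ref{thm:west}.

Appendix A rules out the empty alternative in Theorem \ref{thm:CL}(b) for the groups that we need.

\section{Equivariant contractibility and orbit spaces}

From now on $G$ is a compact Lie group, all subgroups of compact groups are closed, and weakly contractible spaces are nonempty. A $G$-space has \textbf{$G$-CW type} if it is $G$-homotopy equivalent to a $G$-CW complex. We use the following standard facts \cite{May,tD}, with products of complexes given the compactly generated topology.

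Having $G$-CW type is preserved by finite products and by restriction to subgroups. By the equivariant Whitehead theorem, a $G$-map between such spaces is a $G$-homotopy equivalence if it is a weak equivalence on the fixed sets of all subgroups. If $\cF$ is a family of subgroups, closed under conjugation and under taking subgroups, there is a $G$-CW complex $E\cF$ such that $(E\cF)^K$ is weakly contractible for $K\in\cF$ and empty otherwise. Every $G$-CW complex with isotropy groups in $\cF$ has a $G$-map to $E\cF$, unique up to $G$-homotopy.

Our spaces will be metrizable equivariant absolute (neighborhood) retracts, abbreviated $G$-A(N)R. Invariant open subsets, equivariant retracts and finite products of $G$-ANRs are $G$-ANRs.

\begin{theorem}[\cite{An85,An88,AE}]\label{thm:anr}
A Fr\'echet space with a continuous linear $G$-action is a $G$-AR. The orbit space of a $G$-AR is an AR, and that of a $G$-ANR is an ANR. Every $G$-ANR has $G$-CW type.
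\end{theorem}

\begin{theorem}[Oliver's transfer \cite{Ol2,LMM}]\label{thm:transfer}
Let $X$ be a $G$-CW complex, $H\subset G$ a subgroup, and $\pi:X/H\to X/G$ the projection. For every abelian group $A$, there is a homomorphism $\tau:H^*(X/H;A)\to H^*(X/G;A)$ such that $\tau\circ\pi^*$ is multiplication by the Euler characteristic $\chi(G/H)$.
\end{theorem}

\begin{definition}[Virtually toral group]
A compact Lie group is \textbf{virtually toral} if its identity component is a torus, possibly trivial.
\end{definition}

Compact abelian Lie groups are virtually toral, and so are all subgroups of a virtually toral group.

\begin{proposition}\label{prop:descent}
Let $f:X\to Y$ be a $G$-map between spaces of $G$-CW type. If $f:X^K\to Y^K$ is a weak equivalence for every virtually toral $K\subset G$, then the induced map $X/G\to Y/G$ is a homotopy equivalence.
\end{proposition}

\begin{proof}
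We may assume that $X$ and $Y$ are $G$-CW complexes.

\medskip\noindent\textbf{Step 1.} The case where $Y$ is a point.

Let $T$ be a maximal torus of the identity component $G^0$, and let $N$ be its normalizer in $G$. Then $N^0=T$. Since maximal tori are conjugate, $N$ meets every component of $G$. Thus $G/N=G^0/(N\cap G^0)$, which has Euler characteristic $1$.

Every subgroup of $N$ is virtually toral. By the Whitehead theorem $X$ is $N$-contractible, so $X/N$ is contractible. By Theorem \ref{thm:transfer}, $H^*(X/G;A)$ injects into $H^*(X/N;A)$. Taking $A=\Q$ and $A=\Z/p$ for all primes $p$, we see that $X/G$ has the integral homology of a point.

For the fundamental group we argue as in \cite{Ar}. A loop in $X/G$ lifts to a path $\gamma$ in $X$ \cite[II.6.2]{Br}, running from some $x$ to $hx$ with $h\in G$. The closed subgroup generated by $h$ is abelian, so it fixes a point $z\in X$. Choose a path $\alpha$ from $x$ to $z$. As $X$ is simply connected, $\gamma$ is homotopic, relative to its endpoints, to $\alpha$ followed by the reverse of $h\alpha$. The projection of this path is null-homotopic. Hence $X/G$ is a simply connected acyclic CW complex, and so it is contractible.

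\medskip\noindent\textbf{Step 2.} The general case.

Let $E=E\cF$, where $\cF$ is the family of virtually toral subgroups. Step 1, applied to an arbitrary subgroup $H$, shows that $E/H$ is contractible. Over an equivariant cell $G/H\times D^k$ of $X$, the projection
\[
(X\times E)/G\longrightarrow X/G
\]
is the projection $E/H\times D^k\to D^k$, and likewise over the boundary of the cell. By the gluing lemma and induction over skeleta, it is a weak equivalence. The same holds for $Y$.

The map $f\times\mathrm{id}:X\times E\to Y\times E$ is a weak equivalence on $K$-fixed sets for $K\in\cF$, and for $K\notin\cF$ both fixed sets are empty. It is therefore a $G$-homotopy equivalence, and induces a homotopy equivalence of orbit spaces. The proposition follows.
\end{proof}

\section{Orbit spaces of Fr\'echet representations}

In this section, we give a condition under which the orbit space of a linear action is homeomorphic to $\ell^2$.

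\begin{definition}[$G$-module]
A \textbf{$G$-module} is a separable real Fr\'echet space with a continuous linear $G$-action, whose topology is defined by an increasing sequence of invariant norms $\|\cdot\|_k$.
\end{definition}

\begin{definition}[Strong $Z$-set]
A closed subset $A$ of a space $Y$ is a \textbf{strong $Z$-set} if, for every open cover $\mathcal U$ of $Y$, there is a map $f:Y\to Y$ which is $\mathcal U$-close to the identity and satisfies $\overline{f(Y)}\cap A=\emptyset$.
\end{definition}

We recall what we need from infinite-dimensional topology.

\begin{theorem}\label{thm:idt}\
\begin{enumerate}[label=(\alph*)]
\item \textup{(Anderson--Kadec, see \cite{BP})} Every infinite-dimensional separable Fr\'echet space is homeomorphic to $\ell^2$.
\item \textup{\cite{To74}} If $Y$ is a separable completely metrizable AR, then $Y\times\ell^2\cong\ell^2$.
\item \textup{\cite{To85,BBMW}} If $Y$ is a separable completely metrizable ANR, $A\subset Y$ is a strong $Z$-set, and $Y\setminus A$ is an $\ell^2$-manifold, then $Y$ is an $\ell^2$-manifold.
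\item \textup{\cite{HS}} Every homotopy equivalence between $\ell^2$-manifolds is homotopic to a homeomorphism.
\end{enumerate}
\end{theorem}

The next lemma is the Mostow--Palais construction of slices, carried out with linear maps.

\begin{lemma}\label{lem:slice}
Let $V$ be a $G$-module, $x\in V$, and $H=G_x$ its stabilizer. There is a closed $H$-invariant subspace $W\subset V$ of finite codimension such that an open neighborhood of $[x]$ in $V/G$ is homeomorphic to an open subset of $W/H$.
\end{lemma}

\begin{proof}
Continuous equivariant linear maps from $V$ to finite-dimensional representations separate points. Indeed, given $v_0\neq0$, take a continuous functional $\lambda$ with $\lambda(v_0)\neq0$. By the Peter--Weyl theorem, there is a finite-dimensional representation $\rho$ for which
\[
v\longmapsto\int_G\lambda(h^{-1}v)\rho(h)\,\mathrm{d}h
\]
does not vanish at $v_0$. This map is equivariant for left multiplication by $\rho$.

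Subgroups of $G$ satisfy the descending chain condition, so among all such maps $\pi:V\to F$ we can choose one with $G_{\pi(x)}$ minimal. Then $G_{\pi(x)}=H$. Otherwise we could take $h\in G_{\pi(x)}\setminus H$ and add to $\pi$ a summand not vanishing at $hx-x$.

Give $F$ an invariant inner product. Let $\nu$ be the normal space to the orbit at $\pi(x)$, and let $D$ be a small open ball about $\pi(x)$ in $\pi(x)+\nu$. Then $GD\cong G\times_HD$ is open in $F$. The set $S=\pi^{-1}(D)$ is the fiber over $eH$ of the resulting $G$-map $\pi^{-1}(GD)\to G/H$. Hence the open set $\pi^{-1}(GD)$ is $G$-homeomorphic to $G\times_HS$ \cite[II.4]{Br}, and its orbit space is $S/H$. Translation by $-x$ identifies $S$ equivariantly with an open subset of $W=\pi^{-1}(\nu)$.
\end{proof}

\begin{theorem}\label{thm:linear}
Let $V$ be a $G$-module such that $V^K$ is infinite-dimensional for every virtually toral $K\subset G$. Then $V/G$ is homeomorphic to $\ell^2$.
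\end{theorem}

\begin{proof}
The complete invariant metric $\sum_k2^{-k}\min(1,\|v-w\|_k)$ induces a complete metric on $V/G$. Thus, by Theorem \ref{thm:anr}, the orbit space of any $G$-module is a separable completely metrizable AR. By Theorem \ref{thm:idt}(d), it suffices to show that $V/G$ is an $\ell^2$-manifold. By the descending chain condition, we may assume that the theorem holds for all proper subgroups of $G$.

\medskip\noindent\textbf{Step 1.} Reduction to the case $V^G=0$.

Averaging over $G$ gives an invariant topological splitting $V=V^G\oplus V'$, so that $V/G=V^G\times(V'/G)$. If $V^G$ is infinite-dimensional, we conclude by Theorem \ref{thm:idt}(a) and (b). If not, $V'$ satisfies the hypothesis, and it suffices to treat $V'$ because $\R^d\times\ell^2\cong\ell^2$. So we assume $V^G=0$.

\medskip\noindent\textbf{Step 2.} $(V\setminus0)/G$ is an $\ell^2$-manifold.

The stabilizer $H$ of any $x\neq0$ is a proper subgroup. Let $W$ be as in Lemma \ref{lem:slice}. For virtually toral $K\subset H$, the space $W^K$ has finite codimension in $V^K$, and so is infinite-dimensional. By induction, $W/H\cong\ell^2$.

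\medskip\noindent\textbf{Step 3.} The origin is a strong $Z$-set in $V/G$.

For virtually toral $K$, the space $(V\setminus0)^K=V^K\setminus0$ is weakly contractible: a map from a sphere can be deformed into a finite-dimensional subspace, and then coned off to a point outside that subspace. By Proposition \ref{prop:descent} and Theorem \ref{thm:anr}, $(V\setminus0)/G$ is a contractible ANR, and hence an AR.

Let $\mathcal U$ be an open cover of $V/G$. Choose $k$ and $\varepsilon>0$ such that the image of $B=\{\|v\|_k\leq\varepsilon\}$ lies in one member of $\mathcal U$, and put $\Sigma=\{\|v\|_k=\varepsilon\}$. Radial projection retracts $(V\setminus0)/G$ onto $\Sigma/G$, so $\Sigma/G$ is an AR. It is closed in $B/G$, and therefore there is a retraction $B/G\to\Sigma/G$. Extending by the identity, we obtain a self-map of $V/G$ which is $\mathcal U$-close to the identity and whose image misses the open set $\{\|v\|_k<\varepsilon\}/G$.

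\medskip
Theorem \ref{thm:idt}(c) now completes the proof.
\end{proof}

\section{Orbit spaces of torus actions}

In this section, we construct the homology classes which account for the exceptions in Theorems \ref{thm:local} and \ref{thm:west}. Homology has rational coefficients.

Let $U$ be a finite-dimensional unitary representation of a compact abelian Lie group $A$. We write $S(U)$ for the unit sphere, $S^U$ for the one-point compactification based at $\infty$, and $r(A,U)$ for the dimension of the image of $A$ in $\mathrm{GL}(U)$. The space $S^U/A$ is the unreduced suspension of $S(U)/A$. For tori, the homology of these quotients was computed by M. Hughes and E. Swartz \cite{HuS}. We include a proof of the part we need, by the same kind of deletion--contraction argument.

\begin{lemma}\label{lem:parity}\
\begin{enumerate}[label=(\alph*)]
\item $\tilde H_j(S^U/A)=0$ unless $j\equiv r(A,U)\pmod 2$.
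\item Suppose that $A$ is a torus and $U=U_0\oplus L$, where $L$ is a nontrivial one-dimensional representation and $r(A,U_0)=r(A,U)$. Then $\tilde H_*(S^{U_0}/A)\to\tilde H_*(S^U/A)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\dim U$, the case $U=0$ being clear. Since $\tilde H_*(S^U/A)$ is the space of $A/A^0$-invariants in $\tilde H_*(S^U/A^0)$, we may assume that $A$ is a torus. Write $U=U_0\oplus L$ with $\dim_{\CC}L=1$, and put $r=r(A,U)$.

\medskip\noindent\textbf{Case 1.} $L$ is trivial. Then $S^U/A$ is the double suspension of $S^{U_0}/A$, and (a) follows.

\medskip\noindent\textbf{Case 2.} $r(A,U_0)<r$. Then some circle in $A$ acts trivially on $U_0$ and transitively on $S(L)$. Hence $S^U/A=(S^{U_0}/A)\wedge[0,\infty]$ is contractible.

\medskip\noindent\textbf{Case 3.} $L$ is nontrivial and $r(A,U_0)=r$. Let $A'$ be the kernel of the action on $L$. It has codimension one in $A$, and the kernel of its action on $U_0$ is the kernel of $A$ on $U$. Thus $r(A',U_0)=r-1$. We smash the cofiber sequence $(A/A')_+\to S^0\to S^L$ with $S^{U_0}$ and take orbit spaces, which gives a cofiber sequence
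\[
S^{U_0}/A'\longrightarrow S^{U_0}/A\longrightarrow S^U/A\,.
\]
By induction, the first two spaces have reduced homology in degrees of opposite parity. So the long exact sequence breaks up into
\[
0\to\tilde H_j(S^{U_0}/A)\to\tilde H_j(S^U/A)\to\tilde H_{j-1}(S^{U_0}/A')\to0\,,
\]
which proves both (a) and (b).
\end{proof}

\begin{proposition}\label{prop:torus}
Let $T=(S^1)^n$ with $n\geq1$. Let $U=U_1\oplus\dots\oplus U_n$, where the $i$-th circle acts on $U_i=\CC^3$ with weights $1,2,3$ and the other circles act trivially on $U_i$.
\begin{enumerate}[label=(\alph*)]
\item $H_{5n-1}(S(U)/T)\cong\Q$, and complex conjugation acts trivially on this group.
\item Let $X$ be a $T$-ANR such that $X^T=\emptyset$ and $X^K$ is weakly contractible for every proper subgroup $K$. Then there is a $T$-map $S(U)\to X$, and every such map induces an injection $H_{5n-1}(S(U)/T)\to H_{5n-1}(X/T)$.
\end{enumerate}
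\end{proposition}

\begin{proof}
The space $S(U_i)/S^1$ is a weighted complex projective plane. It is a closed connected oriented four-dimensional orbifold, and conjugation preserves its orientation. The space $S^U/T$ is the smash product of the suspensions of these $n$ planes, so (a) follows from the K\"unneth formula.

For (b), let $L_1,L_2,\dots$ list the nontrivial characters of $T$, and put
\[
E=\varinjlim_k S(U\oplus L_1\oplus\dots\oplus L_k)\,.
\]
If $K$ is proper, then $T/K$ is a nontrivial torus and has infinitely many characters, so $E^K$ is an infinite-dimensional sphere. Moreover $E^T=\emptyset$. Hence $E$ and $X$ are both $T$-homotopy equivalent to $E\cF$, where $\cF$ is the family of proper subgroups. Since $T$-maps $S(U)\to E\cF$ exist and are unique up to $T$-homotopy, it suffices to consider the inclusion $S(U)\subset E$. As $r(T,U)=n$, Lemma \ref{lem:parity}(b) applies each time a character is added. The injectivity follows by passing to the limit.
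\end{proof}

\section{Topology of moduli spaces}

Write $\cD=\Diff(M)$, acting on tensors by push-forward. The space $\cM(M)$ is separable and metrizable \cite{Fi}. For $g\in\Met(M)$, let $V_g$ be the space of smooth symmetric two-tensors which are divergence-free with respect to $g$. With the $C^k$ norms of $g$, it is a module over the compact Lie group $\Isom(M,g)$.

\begin{theorem}[Slice theorem \cite{Eb}, see also \cite{Bo,CK}]\label{thm:ebin}
Let $H=\Isom(M,g)$. There is an $H$-invariant set $S\subset\Met(M)$ containing $g$ such that $\cD\times_HS\to\Met(M)$ is an open embedding, together with an $H$-homeomorphism from $S$ onto an open subset of $V_g$ sending $g$ to $0$.
\end{theorem}

We call $S$ a slice at $g$. An $H$-invariant open neighborhood of $g$ in $S$ is again a slice. The sets $S/H$ therefore form a basis of open neighborhoods of $[g]$ in $\cM(M)$.

\subsection{Proof of Theorem \ref{thm:local}}\

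\begin{lemma}\label{lem:infinite}
If $K\subset\Isom(M,g)$ is not transitive on $M$, then $V_g^K$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Averaging a smooth function equal to $0$ on one orbit and $1$ on another, we get a nonconstant invariant function. Its powers are linearly independent because $M$ is connected. So $C^\infty(M)^K$ is infinite-dimensional.

By the Berger--Ebin decomposition \cite{BE}, the space of symmetric two-tensors is the $L^2$-orthogonal sum of $V_g$ and the space of Lie derivatives $\mathcal L_Xg$. The projection $P$ onto $V_g$ is equivariant, so $f\mapsto P(fg)$ maps $C^\infty(M)^K$ to $V_g^K$. If $P(fg)=0$, then $fg=\mathcal L_Xg$ for a conformal Killing field $X$. On a closed manifold of dimension at least two these fields form a finite-dimensional space. Hence the kernel of our map is finite-dimensional.
\end{proof}

\noindent\textbf{Case 1.} $(M,g)$ is not a flat torus.

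Let $H=\Isom(M,g)$, and let $K\subset H$ be virtually toral. If $K$ were transitive, the torus $K^0$ would be transitive as well. An effective transitive action of an abelian group is free, so $(M,g)$ would be a torus with a translation-invariant metric, which we have excluded. By Lemma \ref{lem:infinite} and Theorem \ref{thm:linear}, $V_g/H\cong\ell^2$. By Theorem \ref{thm:ebin}, a neighborhood of $[g]$ is homeomorphic to an open subset of this space.

\medskip\noindent\textbf{Case 2.} $(M,g)$ is a flat torus.

We identify $M$ with $T=\R^n/\Z^n$ and $g$ with a constant inner product. The points at which $\cM(M)$ is not locally homeomorphic to $\ell^2$ form a closed set, so it suffices to treat a dense set of inner products. Each element of $\mathrm{GL}(n,\Z)\setminus\{\pm1\}$ fixes only a proper linear subspace of the symmetric bilinear forms. We may therefore assume that $H=\Isom(M,g)=T\rtimes\{\pm1\}$.

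Then $V_g^H=V_g^T$ is the space of constant tensors, of dimension $d=n(n+1)/2$. Let $V'\subset V_g$ be the complementary subspace of tensors with mean zero, and put $X=V'\setminus0$. We have $V_g/H=\R^d\times(V'/H)$, and $V'/H$ is contractible. Excision and the K\"unneth formula give
\begin{equation}\label{eq:localhom}
H_{5n+d}\big(\cM(M),\cM(M)\setminus\{[g]\};\Q\big)\cong H_{5n-1}(X/H;\Q)\cong H_{5n-1}(X/T;\Q)^{\{\pm1\}}.
\end{equation}
By Lemma \ref{lem:infinite}, $(V')^K$ is infinite-dimensional for every proper subgroup $K\subset T$. Hence $X$ satisfies the hypotheses of Proposition \ref{prop:torus}(b).

Since $n\geq2$, for each $j$ there is a nonzero constant symmetric tensor $A_j$ with $A_j(\nabla x_j,\cdot)=0$. Consider the tensors
\[
\sum_{j=1}^n\sum_{k=1}^3\operatorname{Re}\big(c_{jk}\,e^{-2\pi ikx_j}\big)A_j\,,\qquad c_{jk}\in\CC\,.
\]
They are divergence-free with mean zero, and they form a copy in $V'$ of the representation $U$ of Proposition \ref{prop:torus}. The isometry $x\mapsto-x$ acts on this copy by complex conjugation. By that proposition, the inclusion $S(U)\subset X$ yields a nonzero $\{\pm1\}$-invariant class in $H_{5n-1}(X/T;\Q)$. So the group \eqref{eq:localhom} is nonzero.

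On the other hand, the complement of a point in $\ell^2$ is contractible, so all local homology groups of an open subset of $\ell^2$ vanish. This proves Theorem \ref{thm:local}. \qed

\subsection{Proof of Theorem \ref{thm:psc}}\

We first extend Proposition \ref{prop:descent} from compact groups to $\cD$.

\begin{lemma}\label{lem:global}
Let $X,Y\subset\Met(M)$ be $\cD$-invariant, with $X$ open. Suppose that for every $g\in X$, the space $Y$ is an $\Isom(M,g)$-ANR and $Y^K$ is weakly contractible for every virtually toral $K\subset\Isom(M,g)$. Then the projection $p:(X\times Y)/\cD\to X/\cD$ is a weak equivalence.
\end{lemma}

\begin{proof}
Let $S\subset X$ be a slice at $g$, and let $H=\Isom(M,g)$. The map $([\varphi,s],y)\mapsto[s,\varphi^{-1}y]$ gives a homeomorphism
\[
p^{-1}(S/H)=\big((\cD\times_HS)\times Y\big)/\cD\;\cong\;(S\times Y)/H\,.
\]
The projection $S\times Y\to S$ is a map of $H$-ANRs which satisfies the hypothesis of Proposition \ref{prop:descent}. Hence $p^{-1}(S/H)\to S/H$ is a homotopy equivalence. The sets $S/H$ form a basis for the topology of $X/\cD$, and a map which is a weak equivalence over every member of a basis is a weak equivalence \cite[Theorem 6]{Mc}.
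\end{proof}

\begin{proof}[Proof of (a)]
Put $Z=(\Met(M)\times\Met_{\PSC}(M))/\cD$, with projections
\[
p_1:Z\to\cM(M),\qquad p_2:Z\to\cM_{\PSC}(M)\,.
\]
Both $\Met(M)$ and $\Met_{\PSC}(M)$ are open in the Fr\'echet space of symmetric two-tensors, so they are $H$-ANRs for every isometry group $H$. By Theorem \ref{thm:CL}(a) and Lemma \ref{lem:global}, $p_1$ is a weak equivalence. The same lemma applies to $p_2$, since $\Met(M)^K$ is convex and nonempty for every compact group $K$ of isometries.

Let $\iota:\cM_{\PSC}(M)\to\cM(M)$ be the inclusion. The formula $[g,g']\mapsto[(1-t)g+tg']$ defines a homotopy from $p_1$ to $\iota\circ p_2$, so $\iota$ is a weak equivalence. As $T^3$ has no PSC metric \cite{SY}, Theorem \ref{thm:local} shows that both moduli spaces are $\ell^2$-manifolds. In particular they are ANRs, so $\iota$ is a homotopy equivalence, and Theorem \ref{thm:idt}(d) applies.
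\end{proof}

\begin{proof}[Proof of (b)]
Let $Y=\Met_1(M)$, fix $g_0\in Y$, and put $H_0=\Isom(M,g_0)$. By a theorem of de Rham \cite{dR}, diffeomorphic spherical space forms are isometric. So $Y$ is the $\cD$-orbit of $g_0$, and $Y\cong\cD/H_0$ by Theorem \ref{thm:ebin}. If $S$ is a slice at $g_0$, then $\varphi s\mapsto\varphi g_0$ is a $\cD$-equivariant retraction of the open set $\cD S$ onto $Y$. Thus $Y$ is an $H$-ANR for every isometry group $H$.

For virtually toral $K\subset H$, the space $Y^K$ is nonempty by Lemma \ref{lem:round}, and hence weakly contractible by Theorem \ref{thm:CL}(b). Lemma \ref{lem:global} now gives a weak equivalence
\[
\Met(M)/H_0\;\cong\;(\Met(M)\times Y)/\cD\longrightarrow\cM(M)\,.
\]
The left side is contractible, because the linear contraction of $\Met(M)$ to $g_0$ is $H_0$-equivariant. So $\cM(M)$ is a contractible $\ell^2$-manifold, and it is homeomorphic to $\ell^2$ by Theorem \ref{thm:idt}(d). By (a), so is $\cM_{\PSC}(M)$.
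\end{proof}

\section{Topology of hyperspaces of connected groups}

In this section, we prove Theorem \ref{thm:west}. We may assume that $G$ is nontrivial, and we give it a bi-invariant Riemannian metric. By \cite{An03}, $X=2^G$ is a $G$-AR and $X/G$ is a compact AR.

If $K\subset G$ is a proper subgroup, then $K\backslash G$ is a closed connected manifold of positive dimension, and $X^K\cong2^{K\backslash G}$. This hyperspace is a Hilbert cube \cite{CS}. Moreover, the finite subsets are homotopy dense in it \cite{Cu}, that is, some homotopy starting at the identity takes values in the finite subsets at all positive times. Recall also that the complement of any point in the Hilbert cube is contractible.

\medskip\noindent\textbf{Case 1.} $G$ is a torus of dimension $n$.

The $G$-ANR $X\setminus\{G\}$ satisfies the hypotheses of Proposition \ref{prop:torus}(b). Hence the complement of the point $[G]$ in $X/G$ has nonzero homology in degree $5n-1$, and $X/G$ is not a Hilbert cube.

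\medskip\noindent\textbf{Case 2.} $G$ is not abelian.

By Toru\'nczyk's characterization \cite{To80}, a compact AR is a Hilbert cube if, for every $k$, any two maps $f_1,f_2$ from $[0,1]^k$ into it can be uniformly approximated by maps with disjoint images.

For $\varepsilon>0$, let $e:X\to X$ send a set to its closed $\varepsilon$-neighborhood. This map is $1$-Lipschitz and equivariant, and it moves points by at most $\varepsilon$. Its image $Z$ is compact and invariant, and consists of sets with nonempty interior.

Every virtually toral subgroup $K$ is proper. A finite union of cosets of $K$ has empty interior in $G$, so $X^K\setminus Z$ is homotopy dense in $X^K$. It follows that $O^K\setminus Z\to O^K$ is a weak equivalence for every invariant open set $O\subset X$. By Proposition \ref{prop:descent}, the inclusion
\[
(O\setminus Z)/G\longrightarrow O/G
\]
is a homotopy equivalence for every such $O$. This says that $Z/G$ is locally homotopy negligible in $X/G$. Hence $f_2$ can be approximated by maps missing $Z/G$ \cite[Theorem 2.3]{To78}. Composing $f_1$ with the map induced by $e$ gives an $\varepsilon$-approximation of $f_1$ with image in $Z/G$. The two images are disjoint, and Theorem \ref{thm:west} is proved. \qed

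\appendix
\section{Invariant round metrics}

The following lemma is known for finite groups and for connected groups. We supply the argument for the groups in between, for which we know no convenient reference.

\begin{lemma}\label{lem:round}
Let $M$ be a three-dimensional spherical space form, and let $K$ be a virtually toral group acting smoothly and effectively on $M$. Then $K$ preserves a metric of constant curvature $1$.
\end{lemma}

\begin{proof}
Replacing $K$ by the group of all its lifts to the universal cover, we may assume $M=S^3$. If $K$ is finite, the lemma is a theorem of Dinkelbach and Leeb \cite{DL}. Otherwise $T=K^0$ is a nontrivial torus. By the classification of torus actions on three-manifolds \cite{OR,Ne}, we may assume that $T$ acts on $S^3\subset\CC^2$ by diagonal unitary matrices.

Let $\cN$ be the normalizer of $T$ in $O(4)$. Let $\mathfrak t$ be the Lie algebra of $T$, and let $A$ be the vector space of smooth $T$-invariant maps $S^3\to\mathfrak t$. For $\alpha\in A$, put $\Psi_\alpha(x)=\exp(\alpha(x))x$. Since $S^3$ is simply connected and $T$ is connected, every map $x\mapsto a(x)x$, with $a:S^3\to T$ smooth and $T$-invariant, is of this form.

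\begin{claim}
After conjugating $K$ by a $T$-equivariant diffeomorphism, every $k\in K$ can be written as $\nu\circ\Psi_\alpha$ with $\nu\in\cN$ and $\alpha\in A$.
\end{claim}

\noindent\textbf{Case 1.} $T$ is a circle without fixed points.

The orbifold $B=S^3/T$ is a sphere with at most two cone points, of distinct orders. Give it the conformal structure induced by the round metric. The group $\cN$ induces a maximal compact subgroup of the conformal group of $B$, namely $O(3)$ if there are no cone points and $O(2)$ otherwise. The finite group $K/T$ preserves some conformal structure on $B$. By uniformization, an orientation-preserving orbifold diffeomorphism conjugates its action into that maximal compact subgroup. This diffeomorphism is isotopic to the identity, so it lifts to a $T$-equivariant diffeomorphism of $S^3$.

After this conjugation, $k=\nu\circ\psi$, where $\psi$ normalizes $T$ and induces the identity on $B$. The Euler number of $S^3\to B$ is nonzero, so $\psi$ does not reverse the fibers. Thus $\psi$ is a gauge transformation $x\mapsto a(x)x$.

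\medskip\noindent\textbf{Case 2.} $T$ is a circle acting by $t(z,w)=(tz,w)$.

The orbit space is the disk $D=\{|w|\leq1\}$. By Whitney's theorem on even functions, a diffeomorphism commuting with $T$ has the form $(z,w)\mapsto(a(w)z,f(w))$, with $f\in\Diff(D)$ and $a$ smooth on $D$. Every $f$ occurs, for example with $a^2=(1-|f|^2)/(1-|w|^2)$. A diffeomorphism which inverts $T$ is the composite of such a map with $(z,w)\mapsto(\bar z,w)$. The action of the finite group $K/T$ on $D$ is smoothly conjugate to an orthogonal one. After lifting this conjugation, $k=\nu\circ\psi$, where $\psi$ commutes with $T$ and has $f=\mathrm{id}$. Then $|a|=1$.

\medskip\noindent\textbf{Case 3.} $T$ is the full diagonal torus.

The orbit space is $[0,1]$, with coordinate $s=|z|^2$. A diffeomorphism commuting with $T$ has the form $(z,w)\mapsto(a(s)z,b(s)w)$ with $a,b$ smooth. It induces an increasing diffeomorphism of $[0,1]$, and every such diffeomorphism occurs. So we may arrange that each $k$ acts on $[0,1]$ by $s\mapsto s$ or $s\mapsto1-s$. Conjugation by $k$ permutes the two isotropy circles, so it agrees on $T$ with conjugation by some $\nu\in\cN$. Then $\nu^{-1}k$ commutes with $T$ and induces the identity on $[0,1]$, whence $|a|=|b|=1$. The claim is proved.

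\medskip
In each case, an orthogonal map which commutes with $T$ and preserves every $T$-orbit lies in $T$. Hence $\Psi_\beta\in\cN$ exactly when $\beta$ is constant, and the cosets $\cN\Psi_\beta$ are parametrized by the vector space $A/\mathfrak t$. For $k=\nu\circ\Psi_\alpha$, we have
\[
\Psi_\beta\circ k=\nu\circ\Psi_{\nu^*\beta+\alpha}\,,\qquad\text{where }\nu^*\beta=\mathrm{Ad}(\nu^{-1})\circ\beta\circ\nu\,.
\]
So right multiplication defines an affine action of $K$ on $A/\mathfrak t$, in which $T$ acts trivially. The barycenter of an orbit of the finite group $K/T$ is a fixed point $[\beta]$. The pull-back of the round metric by $\Psi_\beta$ is then $K$-invariant.
\end{proof}

\end{document}
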